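\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{quest}[thm]{Question}
\numberwithin{equation}{section}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\fib}{fib}
\DeclareMathOperator{\colim}{colim}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\MS}{SS}
\DeclareMathOperator{\CC}{CC}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\cC{\mathcal C}\def\D{\mathcal D}\def\F{\mathcal F}
\def\G{\mathcal G}\def\cH{\mathcal H}\def\K{\mathcal K}
\def\cO{\mathcal O}\def\cU{\mathcal U}\def\cV{\mathcal V}
\def\Sp{\widetilde{\mathrm{Sp}}}
\def\al{\alpha}\def\be{\beta}\def\de{\delta}\def\ep{\epsilon}
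\def\la{\lambda}\def\si{\sigma}\def\th{\theta}\def\om{\omega}
\def\La{\Lambda}\def\Om{\Omega}\def\Si{\Sigma}
\def\ra{\rightarrow}\def\ot{\otimes}\def\op{\oplus}\def\iy{\infty}
\def\hp{\tfrac\pi2}

\begin{document}
\title[Special Lagrangian cycles and Bridgeland stability]{Special
Lagrangian cycles and Bridgeland stability in compact Calabi--Yau manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $(M,J,\om,\Om)$ be a compact Calabi--Yau $n$-fold. The Thomas--Yau
conjecture, in the form stated by Akaho and Joyce, predicts that $\Om$
defines a Bridgeland stability condition on the derived Fukaya category of
$M$, enlarged by suitable singular Lagrangians, and that stable objects are
represented by special Lagrangians.

We prove the existence assertions of this conjecture for every such $M$, in
every dimension, taking singular special Lagrangians to be integral cycles.
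In particular, each unobstructed graded Lagrangian $L$ in $M$ is homologous
to a finite sum of special Lagrangian cycles, its Harder--Narasimhan factors,
whose phases lie in the range of the phase function of $L$. Uniqueness and
smoothness of the cycles are not proved.

The proof uses no geometric flow. We construct a family of $t$-structures
with length functions on microlocal sheaves on $\C^n$, prove a regularity
theorem for their truncations, and transfer both to $M$ by showing that
modules over the Fukaya category over the Novikov ring are locally sheaves.
\end{abstract}
\maketitle

\section{Introduction}
\label{s1}

Let $(M,J,\om,\Om)$ be a compact \emph{almost Calabi--Yau $n$-fold}, that is,
a compact K\"ahler manifold with a nowhere vanishing holomorphic $n$-form.
Ricci-flatness is allowed but not required. A \emph{grading} of an oriented
Lagrangian $L$ is a function $\th_L:L\ra\R$ with $e^{-i\th_L}\Om|_L>0$. By a
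\emph{brane} we mean a compact, connected, embedded, graded Lagrangian with a
relative spin structure, for a fixed background class, and a bounding cochain
\cite{FOOO}. Branes are objects of the Fukaya category over the Novikov field
$\La$. A \emph{special Lagrangian cycle of phase $\phi$} is a closed integral
$n$-current whose oriented tangent planes $\Pi$ are almost all Lagrangian with
$e^{-i\phi}\Om|_\Pi>0$.

Thomas and Yau \cite{TY} conjectured that special Lagrangians exist under a
stability condition. One of the motives of Akaho and Joyce \cite[\S1]{AJ} for
developing immersed Floer theory was a categorical version of this: $\Om$
should define a stability condition in the sense of Bridgeland \cite{Br} on
the derived Fukaya category, and each stable object should have a unique
special Lagrangian representative. They pointed out that the category must
first be enlarged, by immersed and perhaps by singular Lagrangians. Joyce
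\cite[Conj.~3.2]{Jo} later gave a detailed form of the conjecture. Our main
theorem supplies an enlargement and proves the two existence statements.
Phases of objects are measured in radians, so that the shift $[1]$ adds $\pi$.

\begin{thm}
\label{main}
Let $(M,J,\om,\Om)$ be a compact almost Calabi--Yau $n$-fold, and $\mathbb L$
a nonempty countable set of pairwise transverse branes. There is a
$\La$-linear triangulated category $\G$, containing the derived Fukaya
category of\/ $\mathbb L$ as a full triangulated subcategory, with the
following properties.
\begin{itemize}
\item[(a)] Each object $X$ has a closed support $\MS(X)\subset M$ of finite
$n$-dimensional measure, which carries a Lagrangian integral cycle $\CC(X)$.
For a brane $L$ both are $L$. The class $[\CC(X)]\in H_n(M;\Z)$ is invariant
under isomorphism and additive on exact triangles.
\item[(b)] $Z(X)=\int_{\CC(X)}\Om$ is the central charge of a Bridgeland
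stability condition on $\G$, with the support property with respect to
$H_n(M;\Z)$.
\item[(c)] Every nonzero semistable object of phase $\phi$ is isomorphic to an
object $X$ for which $\CC(X)$ is a nonzero special Lagrangian cycle of phase
$\phi$, with support exactly $\MS(X)$.
\item[(d)] The phases of the Harder--Narasimhan factors of a brane
$L\in\mathbb L$ lie in $[\min\th_L,\max\th_L]$. In particular, special
Lagrangian branes are semistable.
\end{itemize}
\end{thm}

Two consequences can be stated without mentioning $\G$.

\begin{cor}
\label{cor1}
For every brane $L$ in $M$ there are $k\ge1$ and nonzero special Lagrangian
cycles $S_1,\ldots,S_k$, of phases
$\max\th_L\ge\phi_1>\cdots>\phi_k\ge\min\th_L$, with
$[L]=[S_1]+\cdots+[S_k]$ in $H_n(M;\Z)$.
\end{cor}

\begin{cor}
\label{cor2}
For each $\gamma\in H_n(M;\Z)$ there is $\ep>0$ with the following property.
If a brane $L$ in the class $\gamma$ has $\max\th_L-\min\th_L<\ep$, then $L$
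is semistable, and $\gamma$ contains a special Lagrangian cycle.
\end{cor}

A compact, connected, embedded spin Lagrangian with $b^1=b^2=0$ admits a
grading and a bounding cochain \cite[\S13.3]{AJ}. So the corollaries apply,
for example, to all Lagrangian spheres when $n\ge3$.

We do not prove that the representative in (c) is unique, or that it is an
immersed submanifold. Nor do we prove that the Harder--Narasimhan factors of a
brane lie in the subcategory generated by smooth branes. From Floer theory we
use only the facts (F1)--(F3) stated in \S\ref{s61}, which belong to the
theory of Fukaya, Oh, Ohta and Ono \cite{FOOO,FOOO2,Fu1,Fu2}.

Earlier work treats special geometries or is conditional. Schoen and Wolfson
\cite{SW} minimize area among Lagrangian surfaces, but the minimizers need not
be special. Lotay and Oliveira \cite{LO} prove circle-invariant cases of the
Thomas--Yau conjecture in dimension two. Stoppa \cite{St} treats certain
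Lagrangian spheres in K3 surfaces, and Fan \cite{Fan} certain products. Y.~Li
\cite{LiY} proposes a variational programme for integral currents in Stein
manifolds, based on the functional of Solomon \cite{So}. Kapota and Solomon
\cite{KaSo} deduce a stability condition with special Lagrangian
representatives from conjectures on an evolution of special Lagrangians with
boundary, and verify these conjectures on the two-torus. Haiden, Katzarkov,
Kontsevich and Pandit \cite{HKKP} propose a general categorical framework for
such problems.

Here is the idea of the proof. Over the Novikov ring $\La_0$ a brane $X$
remembers its position in $M$, and the cone $X/T^N$ of $T^N:X\ra X$ is built
from small local pieces. We truncate $X/T^N$ at a phase $\phi$, and so factor
$T^N$ as $X\ra X_N\ra X$. This solves an obstacle problem: away from $X$, the
object $X_N$ is special Lagrangian of phase $\phi$. A local regularity theorem
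shows by continuity in $N$ that $X_N$ has finite volume. Since $\Om$ is closed,
the volume is bounded independently of $N$. The limit as $N\ra\iy$ is the part
of $X$ of phase at most $\phi$. This follows the pattern of Langton's
semistable reduction \cite{La}, and $X_N$ is an analogue of the configurations
in \cite{KaSo}.

The local truncations are constructed by induction on the dimension. The
inductive step adapts Liu's stability conditions on products \cite{Liu}, which
rest on \cite{AP}. The monotonicity of $t$-structures under convex
Hamiltonians is modelled on the Bayer property used by C.~Li \cite{LiC}. Our
length functions are categorical versions of Solomon's functional. Counting
bars to measure volume goes back to \c Cineli, Ginzburg and G\"urel
\cite{CGG}, and describing a category on $M$ through Darboux balls to Tamarkin
\cite{Ta2}.

Section \ref{s2} recalls microlocal sheaves, and \S\ref{s3} introduces
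weighted $t$-structures. Section \ref{s4} constructs those attached to the
flat holomorphic volume form, and \S\ref{s5} proves the regularity theorem.
Floer theory enters in \S\ref{s6}. Section \ref{s7} proves the results above
and ends with some questions.

\section{Background material on sheaves over the Novikov ring}
\label{s2}

\subsection{Microsupports and cut-offs}

Let $\La_0$ be the ring of series $\sum a_iT^{\la_i}$ with $a_i\in\R$ and
$0\le\la_i\ra\iy$, and $\La$ its field of fractions. Let $\D_0$ be the derived
$\iy$-category of almost $\La_0$-modules $V$ with $V\ot\La=0$. Here
\emph{almost} means that modules killed by all $T^\de$, $\de>0$, are set to
zero. Any complex $V$ is regarded as an object of $\D_0$ by passing to
$\fib(V\ra V\ot\La)$. For complete complexes this does not change almost
morphisms. We write $X/T^c=\cone(T^c:X\ra X)$, so that
\[
X[1]=\colim_NX/T^N,\qquad X/T^c\cong X\op X[1]\quad\text{if $T^c$ kills $X$.}
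\]
Two objects are \emph{$\de$-close} if there are maps between them with both
composites $T^\de$. A finite torsion complex is a sum of shifts of modules
$\La_0/T^a$, called its \emph{bars}, of \emph{length} $a$. For $V\in\D_0$ let
$b_\de(V)$ be the supremum of the $r$ for which $(\La_0/T^\de)^r$ embeds in
$H^*(V)$.

Let $\D=\D_n$ be the category of sheaves on $\R^n$ with values in $\D_0$. It
is the Novikov form of Tamarkin's category \cite{Ta1,Ku,KZ}. An object $X$ has
stalks $X_x$, and a closed \emph{support} (microsupport) $\MS(X)$ in
$T^*\R^n=\C^n$, where $z=x+i\xi$. An isomorphism \emph{on} an open set $W$, or
\emph{near} a point, means one in the quotient by the objects with no support
there. For continuous $f$ let $\cO(f)$ be the sheaf of elements of $\La$ of
valuation $>-f$. For smooth $f$ its support is the graph of $df$. If $f\le g$
are smooth and $g-f$ has compact support, then $\cone(\cO(f)\ra\cO(g))$ is
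called a \emph{lens}. Its \emph{sweep} is the union of the graphs of
$d(f+s(g-f))$ over $\supp(g-f)$ for $s\in[0,1]$.

We use the following standard facts \cite{KS,Ta1,GKS,Kuo,GV,KSZ,Zh}.
\begin{itemize}
\item[(S1)] A time-dependent Hamiltonian $h$ with bounded Hessian gives an
equivalence $e^h$ of $\D$, which moves supports by the flow $\varphi_h$. These
are compatible with composition and homotopy of paths. For $f=f(x)$ we have
$e^f=\cO(f)\ot-$. Linear Hamiltonians give \emph{translations}, and quadratic
ones an action of the universal cover $\Sp$ of the linear symplectic group.
\item[(S2)] For $a\le b$ there are continuation maps $e^a\ra e^b$, equal to
$T^c$ when $b=a+c$. For $h\ge0$ the \emph{cut-off} $X_h=\cone(X\ra e^hX)$ is
killed by $T^{2\sup h}$, is supported in
$\supp h\cap(\MS X\cup\varphi_h\MS X)$, and depends only on $X$ near
$\supp h$. It is isomorphic to $X/T^c$ on any open set where $h=c=\sup h$. We
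have $\cone(e^aX\ra e^bX)=e^a(X_k)$ with $k_t=(b_t-a_t)\circ\varphi_a^t$.
\item[(S3)] $\MS(X)$ misses an open set $W$ if and only if $\Hom^*(G,X)=0$ for
all lenses $G$ with sweep in $W$. The localizing subcategory $\D(W)$ generated
by these lenses contains all objects with compact support in $W$. The
projection to it preserves colimits, and
$\D(W\times W')=\D(W)\ot_{\D_0}\D(W')$. Colimit-preserving $\La_0$-linear
functors are given by kernels.
\item[(S4)] If $|\xi|\le R$ on $\MS(X)$ over a convex open set $V\ni x$, then
$X|_V$ is naturally $CR\operatorname{diam}(V)$-close to the constant sheaf
with stalk $X_x$.
\end{itemize}

We put $\Om_0=\bigwedge_j(i\,dz_j)$, and grade graphs so that the graph of
$df$ has phase $\sum_j(\hp+\arctan\kappa_j)$, where the $\kappa_j$ are the
eigenvalues of the Hessian. By (S1), each graded Lagrangian plane or germ $L$
has an object $\cO_L$, which is $\cO(f)$ for a graph.

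For a real linear function $\ell$ on $\C^n$ and continuous $f:\R\ra\R$, define
the \emph{ridge operator} $e^{f(\ell)}$ by conjugating $\cO(f(x_1))\ot-$. The
\emph{shear} $S_\ell(s)$ is the case $f(\ell)=s\ell^2/2$. A product of shears
with $s\ge0$ is called \emph{positive}. Let $H_j\subset\Sp$ be the subgroup
acting on $z_j$, and $R_j(s)=e^{s|z_j|^2/2}\in H_j$. Then $R_j(\pi)$ is the
reflection in $x_j$ followed by $[1]$. For $0<s<\pi$ we have
$R_j(s)=S_{x_j}(\tan\frac s2)S_{\xi_j}(\sin s)S_{x_j}(\tan\frac s2)$. So
$R_j(s)$ and all nearby elements of $H_j$ are positive.

\subsection{Tame objects and approximation by translates}
\label{s22}

\begin{dfn}
An object $X$ is \emph{tame} if $T^\de:X\ra X$ is a compact morphism for all
$\de>0$. Let $\K$ be the triangulated category of compactly supported tame
$X\in\D$ such that, for each $g\in\Sp$, the stalks of $gX$ have boundedly many
bars in a bounded range of degrees. Piecewise linear lenses lie in $\K$, being
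semialgebraic, and they generate $\D$. Hence every object is a filtered
colimit of objects of $\K$, and $X$ is tame if and only if each
$T^\de:X\ra X$ factors through $\K$.

A family of objects is \emph{tight} if one power of $T$ kills them all, and for
each $\de>0$ there is a compact set $K$ such that $T^\de$ on each member
factors through an object supported in $K$. A single tame object is a tight
family.
\end{dfn}

If two functors are naturally close on objects supported in $K$, they are
close on the members of such a family, at an extra cost of $\de$. So (S4)
applies to tight families when $V$ is small. We use it together with two
devices.

The first is the \v Cech resolution. Covering $\R^n$ by small boxes $V$ writes
$X$ as an extension, in a number of steps depending only on $n$, of sums of
shifts of the objects $X\ot\R_V$. Each of these is close to $X_x\ot\R_V$. So
if the stalks of a member $X$ of a tight family over a closed set $S$ are
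killed by $T^\de$, then $X\ot\R_S$ is killed by $T^{C\de}$, with $C=C(n)$.

The second is a cut-off $\Xi$. Take a compactly supported piecewise linear
$f\ge0$ which equals its maximum $N$ on $[-R,R]$. Let $\Xi$ be the composite
of the cut-offs by $f(\xi_1),\ldots,f(\xi_n),f(x_1),\ldots,f(x_n)$, in this
order. All $\Xi X$ are supported in one compact set. If $X$ is supported in
$(-R,R)^{2n}$ and killed by $T^N$, it is a summand of $\Xi X$. Now
$\Xi(\La_0\ot\R_V)\in\K$, so the \v Cech resolution gives a criterion:
\begin{equation}
\label{tame}
\parbox{.85\textwidth}{a compactly supported $X$ which is killed by a power of
$T$, and has $b_\de(X_x)<\iy$ for all $x$ and $\de>0$, is tame.}
\end{equation}

\begin{lem}
\label{ridge}
Fix a tight family, a convex function $f(\ell)$ and $\de>0$. There is $N$ such
that, for each member $X$, the object $e^fX$ is $\de$-close to some
$\cone(A\ra B)$, and $e^{-f}X$ is $\de$-close to some $\fib(B'\ra A')$. Here
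$A,B,A',B'$ are $\de$-close to sums of at most $N$ translates $e^{s\ell}X$.
\end{lem}

\begin{proof}
On the relevant compact interval, approximate $f$ by the maximum of supporting
affine functions $l_1,\ldots,l_N$ with increasing, closely spaced slopes. The
sequence
\[
0\ra\textstyle\bigoplus_i\cO(\min(l_i,l_{i+1}))\ra\bigoplus_i\cO(l_i)
\ra\cO(\max_il_i)\ra0
\]
is exact, and $\min(l_i,l_{i+1})$ is uniformly close to $l_i$ on the interval.
For $-f$ use the dual sequence, with maxima and minima exchanged.
\end{proof}

Consequently, if $X'$ is tame and $\Hom^{\le0}(e^{s\ell}X',X'')=0$ for all $s$,
then
\begin{equation}
\label{bayer}
\Hom^{\le0}(e^fX',X'')=0=\Hom^{<0}(e^{-f}X',X'')
\quad\text{for all convex $f(\ell)$,}
\end{equation}
because these groups are killed by every $T^\de$.

\begin{lem}
\label{hull}
Suppose $X'\ra X\ra X''$ is an exact triangle satisfying \eqref{bayer}. If $X$
is supported in $\{\ell\le c\}$, then so are $X'$ and $X''$.
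\end{lem}

\begin{proof}
Let $f=\max(\ell-c,0)$. The condition on $X$ says that $X_f=0$. So
$Y=X'_f\cong X''_f[-1]$ is an extension of $e^fX'$ and $X'[1]$, and also of
$e^fX''[-1]$ and $X''$. By \eqref{bayer} there are no maps from the first pair
to the second. Hence $Y=0$.
\end{proof}

\section{Weighted $t$-structures}
\label{s3}

\subsection{Definition and first properties}

\begin{dfn}
A \emph{weighted $t$-structure} $\si$ on $\D$ consists of the following data,
invariant under translations.
\begin{itemize}
\item[(i)] A $t$-structure whose aisle $U=\D^{\le0}$ is generated under
colimits and extensions by tame objects, and whose truncations preserve
tameness. Then $V=U^\perp=\D^{\ge1}$ is closed under filtered colimits.
\item[(ii)] A nonzero \emph{length} $\la$ on the heart, with values in
$[0,\iy]$, which is additive on short exact sequences and continuous on
filtered unions.
\end{itemize}
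Put $\la^k(X)=\la(H^kX)$, $|X|_\si=\sum_k\la^k(X)$ and
$|X|^\de_\si=\sum_k\la(T^\de H^kX)$. Call $X$ \emph{finite} if it is tame and
cohomologically bounded, with $|X|_\si<\iy$. Then put
$\chi_\si(X)=\sum_k(-1)^k\la^k(X)$. We require all objects of $\K$ to be
finite.

Write $\si\le\si'$ if $U'\subset U$, and $\si[1]$ for the shift of $\si$, with
aisle $U[1]$. We call $\si,\si'$ \emph{adjacent} if $\si\le\si'\le\si[1]$ or
$\si'\le\si\le\si'[1]$.
\end{dfn}

For a triangle $X\ra Y\ra Y'$ we have $|Y|^{\de+\eta}\le|X|^\de+|Y'|^\eta$. If
$T^\de:X\ra X$ factors through $Y$, then $|X|^{\de+\eta}\le|Y|^\eta$. Also
$|X|=\sup_\de|X|^\de$. So $|\cdot|$ is lower semicontinuous, both for
closeness and under filtered colimits, and $|X|^\de<\iy$ for tame $X$. If $X$
is finite then $|X/T^\de|\ra0$ as $\de\ra0$. If $X,Y$ are finite and
$\de$-close, the cone of $X\ra Y$ is killed by $T^{2\de}$, which gives
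\begin{equation}
\label{chiclose}
|\chi(X)-\chi(Y)|\le|X/T^{2\de}|+|Y/T^{2\de}|.
\end{equation}

The next lemma shows that translation invariance alone makes a length control
all stalks.

\begin{lem}
\label{faith}
Fix $\si$, a tight family and $\de>0$. There is $C$ with
$b_\de(X_x)\le C|X|_\si$ for all members $X$ and all $x$. There is $c>0$ such
that members with $|X|_\si<c$ are killed by $T^\de$.
\end{lem}

\begin{proof}
Some $G_0\in\K$ has $|G_0|>0$. It is a summand of an iterated extension of
copies of $G=G_0/T^{\de/2}$, so $|G|^\eta>0$ for some $\eta>0$. Each bar of
length at least $\de$ in a finite complex $V$ contributes a shift of $G$ as a
summand of $G\ot V$. Passing to colimits,
$b_\de(X_x)|G|^\eta\le|G\ot X_x|^\eta$. We must bound the right side by
$C|X|$. By tightness we may assume that $x$ lies in a fixed compact set.

For suitable $\Xi$, the object $G\ot X_x$ is a summand of $\Xi(G\ot X_x)$.
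Apply the \v Cech resolution with very small boxes $V$, with centres $y$. Only
finitely many pieces $G\ot X_x\ot\R_V$ are nonzero. Each is as close as we
wish to $G_y\ot\tau X\ot\R_V$, where $\tau$ translates $x$ to $y$, and $G_y$ is
a finite complex of free modules. So it suffices to bound
$|\Xi(\tau X\ot\R_V)|^{\eta'}$ by $C|X|$, for given $V$ and $\eta'>0$.

Write $V=\prod V_i$ and $f=-s\sum_i\operatorname{dist}(x_i,V_i)$. The cone of
$\tau X\ot\R_V\ra e^f\tau X$ has no support where $\xi$ is bounded, once $s$
is large compared with the support of $X$. So $\Xi$ kills this cone, up to an
arbitrarily small error for a tight family. Finally, $\Xi e^f$ is built from
cones and composites of ridge operators of differences of convex functions.
Lemma \ref{ridge} gives the bound.

The second assertion follows from the first and \S\ref{s22}.
\end{proof}

Thus a tame object of length zero is zero. By \eqref{tame}, a compactly
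supported object which is killed by a power of $T$ and has $|X|_\si<\iy$ is
tame.

\begin{lem}
\label{formal}
Let $\si,\si'$ be weighted $t$-structures.
\begin{itemize}
\item[(a)] Convex ridge operators preserve $U$, so $g\si\ge\si$ for positive
$g$. Truncation preserves the property of being supported in a given closed
convex set.
\item[(b)] If $\si,\si'$ are adjacent, both truncations preserve the objects
which are finite for both.
\item[(c)] Suppose $\si[-1]\le\si'\le\si[1]$. Let $\K'\supset\K$ be a
triangulated category of objects finite for both, closed under both
truncations, on which $\chi_\si=\chi_{\si'}$. Then $\si=\si'$.
\item[(d)] Let $\K'\supset\K$ be a translation invariant triangulated category
of tame objects with an invariant bounded $t$-structure. Let $\chi\ne0$ be an
invariant additive function on $\K'$ which is nonnegative on the heart, with
$\chi(H^0(G/T^\de))\ra0$ as $\de\ra0$ for all $G\in\K'$. These data extend to
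a unique weighted $t$-structure.
\end{itemize}
\end{lem}

\begin{proof}
(a) Apply \eqref{bayer} to the tame generators of $U$, and then Lemma
\ref{hull}.

(b) The two $t$-structures together filter an object. Each piece is, up to
shift, a subquotient of a cohomology object for $\si$ and also of one for
$\si'$.

(d) Let $U$ be generated by $\K'^{\le0}$. The generators are tame, so
$U^\perp$ is closed under filtered colimits, and it contains $\K'^{\ge1}$. The
truncations are $\La_0$-linear and extend those of $\K'$, so they preserve
tameness. Let $A'$ be the heart of $\K'$. Then $\chi$ extends to an additive
function on $\operatorname{Ind}(A')$, continuous on filtered unions: on a
quotient $G/K$ with $G\in A'$ take the infimum of $\chi(G/K')$ over finitely
generated $K'\subset K$, and in general take the supremum over finitely
generated subobjects. Compose this with $H^0$ of the restricted Yoneda functor
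$\D\ra\operatorname{Ind}(\K')$. That functor is exact and left $t$-exact. It
commutes with filtered colimits up to objects killed by all $T^\de$, and these
have length zero by the last hypothesis. So it is right $t$-exact up to length
zero, and we obtain $\la$. Uniqueness holds because every object is a filtered
colimit of objects of $\K$.

(c) Let $X\in\K'$ be in the heart of $\si$. Then $Y=\tau'_{\ge1}X$ lies in the
heart of $\si$, and $Y[1]$ lies in that of $\si'$. So $\chi(Y)=0$ and $Y=0$.
Thus $U\cap\K'\subset U'$, and conversely by symmetry. Now use (d).
\end{proof}

\subsection{Linearity of Euler characteristics}

\begin{prop}
\label{stair}
Let $X$ be tame and compactly supported. Let $f,g,u,v$ be $C^2$ functions of
$\ell$ with $f+g=u+v$, $f''<g''$ and $f''\le u''\le g''$. Write
$|f|=|e^fX|_\si$ and $\chi(f)=\chi_\si(e^fX)$. Then
\[
|u|+|v|\le|f|+|g|,\qquad|g|\le|f|+|u|+|v|,\qquad|f|\le|g|+|u|+|v|.
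\]
If all four objects are finite, then $\chi(u)+\chi(v)=\chi(f)+\chi(g)$.
\end{prop}

\begin{proof}
We may assume that $\ell=x$ is a base coordinate, $f=0$, $|x|\le R$ on
$\MS(X)$, and $g':\R\ra\R$ is a diffeomorphism. In the $(x,\xi)$-plane draw
the lines $\xi=i\eta$ and the curves $\xi=g'(x)+j\eta$ for $1\le i,j\le N$.
They cross only over points where $g'\in\eta\Z$. Given $\de$, for small $\eta$
there is a finite set $S\subset[-R,R]$ of such points with this property: some
$C^1$ function $\tilde u$, whose second derivative switches between $0$ and
$g''$ at the points of $S$, is within $\de$ of $u$ on $[-R,R]$.

At each crossing over $S$, reconnect the strands so that each passes from line
to curve or from curve to line. This gives the graphs of the derivatives of
$2N$ convex functions $s_m$. On $[-R,R]$, and up to affine functions, $N-O(1)$
of them equal $\tilde u$ and $N-O(1)$ equal $g-\tilde u$. The others come from
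a finite list which does not depend on $N$.

A horizontal piece of the graph of $s_m'$ gives a supporting line of $s_m$,
and hence a map $\cO(i\eta x)\ra\cO(s_m)$ which is an isomorphism over that
piece. Take the sum of all these maps. Its cone is supported on the $N$
disjoint curves, and is isomorphic to $\cO(g+j\eta x)$ near a general point of
the $j$th. After $e^{-g}$ and a Fourier transform it is a sheaf supported at
$N$ points, so it splits. We get a triangle
\[
\textstyle\bigoplus_ie^{i\eta x}X\ra\bigoplus_me^{s_m}X\ra
\bigoplus_je^{g+j\eta x}X.
\]
Apply the subadditivity of $|\cdot|^\ep$, divide by $N$, and let $N\ra\iy$ and
then $\de,\ep\ra0$. The exceptional $s_m$ contribute $O(1)$, as they give tame
objects. This proves the inequalities. The same triangle gives
$\chi(\tilde u)+\chi(g-\tilde u)=\chi(0)+\chi(g)$. Applied to $X/T^\ep$, it
bounds $|e^{\tilde u}X/T^\ep|+|e^{g-\tilde u}X/T^\ep|$ by
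$|X/T^\ep|+|e^gX/T^\ep|$, uniformly in $\tilde u$. So \eqref{chiclose} lets us
take $\de\ra0$.
\end{proof}

\begin{cor}
\label{lin}
Let $H$ be $\Sp$ or some $H_j$. Suppose $X$ is compactly supported, and finite
for $g\si$ for all $g$ in a nonempty open subset of $H$. Then it is finite for
all $g\in H$, and $F(g)=\chi_{g\si}(X)$ is real analytic. On the span of the
iterated left invariant derivatives of $F$, the generator of any
$R_j(s)\in H$ is diagonalizable with eigenvalues in $\{0,\pm i\}$.
\end{cor}

\begin{proof}
By Proposition \ref{stair}, finiteness on an interval of a coset
$\{gS_\ell(s)\}$ extends to the whole coset. There $F$ is midpoint affine and
locally bounded, hence affine. Shears generate $H$, so the first claim
follows. In local coordinates $gS_{\ell_1}(s_1)\cdots S_{\ell_d}(s_d)$ the
function $F$ is affine in each $s_i$, so it is a polynomial. It is killed by
the squares of the generators of the shears. These span an
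$\operatorname{Ad}$-invariant subspace of the enveloping algebra, so they kill
all derivatives of $F$ too. Finally, the quotient of $U(\mathfrak{sl}_2)$ by
the square of a nonzero nilpotent element is semisimple, with simple modules
of dimensions one and two.
\end{proof}

\section{A slicing for sheaves on $\C^n$}
\label{s4}

For $g\in\Sp$, let $|X|_g$ be the integral over $x\in\R^n$ of the total length
of the cohomology of $(g^{-1}X)_x$. Let $\chi_g(X)$ be the same integral with
alternating signs. Put $R_I=\prod_{j\in I}R_j(\hp)$ for
$I\subset\{1,\ldots,n\}$, and define constants $c_I$ by
$\Im\Om_0=\sum_Ic_I(R_I)_*dx$, where $dx=dx_1\wedge\cdots\wedge dx_n$.

\begin{thm}
\label{slicing}
There is a weighted $t$-structure $\si$ on $\D_n$, at bounded distance from
the standard $t$-structure, with the following properties.
\begin{itemize}
\item[(i)] $\si(\phi)=R_j(\phi)\si$ is independent of $j$, and
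$\si(\pi)=\si[1]$.
\item[(ii)] If $X$ is tame, bounded and compactly supported, then
$|X|_\si\le\sum_I|X|_{R_I}$. If this sum is finite, then
$\chi_\si(X)=\sum_Ic_I\chi_{R_I}(X)$.
\item[(iii)] If $\Pi$ is a product of graded lines, with phase in $(0,\pi)$,
then $(\cO_\Pi)_h$ lies in the heart for all sufficiently $C^\iy$-small
$h\ge0$ supported in a given ball.
\item[(iv)] The dilation $z\mapsto rz$, $T\mapsto T^{r^2}$ preserves the
$t$-structure and multiplies lengths by $r^{n+2}$.
\end{itemize}
\end{thm}

We first derive consequences of the theorem in a fixed dimension, as they are
needed in the induction.

\subsection{Phases and mass}

Write $U(\phi),V(\phi),\la_\phi,\chi_\phi,|\cdot|_\phi$ for the data of
$\si(\phi)$. By Lemma \ref{formal}(a), $\si(\phi)$ increases with $\phi$. An
object of $U(a)\cap V(b)$ is said to lie in the \emph{window} $(a,b]$. The
heart of $\si(\phi)$ is the window $(\phi,\phi+\pi]$. The \emph{mass} of a
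bounded tame object is $m(X)=\frac12\int_0^\pi|X|_\phi\,d\phi$. It is
subadditive on triangles, and additive when $X$ is cut into windows.

For a compactly supported or periodic Hamiltonian put
$\|h\|=C_0\int_0^1\!\int|\zeta|^2|\hat h_t|\,dt$, where
$h_t=\int e^{i\zeta\cdot z}\hat h_t(d\zeta)$. This is invariant under
$h\mapsto r^2h(\cdot/r)$. For a ridge function $f(\ell)$ with $|d\ell|=1$ put
$\|f\|=C_0\sup|f''|$. We take $C_0=2n$.

\begin{prop}
\label{mass}
Assume Theorem {\rm\ref{slicing}} in dimension $n$. Let $h$ be of any of these
three kinds.
\begin{itemize}
\item[(a)] $e^hU(\phi)\subset U(\phi-\|h\|)$ and
$e^hV(\phi)\subset V(\phi+\|h\|)$. Elements of $\Sp$ near $1$ move windows by
arbitrarily little.
\item[(b)] $\si$ is invariant under $\mathrm{SU}(n)$.
\item[(c)] For bounded tame $X$ and any $\psi$, the mass $m(X)$ is comparable
to $|X|_\psi+|X|_{\psi+\pi/2}$. Moreover $m(e^hX)\le Ce^{C\|h\|}m(X)$, and
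$m(gX)\le C(g)m(X)$ for $g\in\Sp$.
\item[(d)] On compactly supported objects of finite mass,
$\chi_\phi=\Im(e^{-i\phi}Z_0)$ for an additive complex function $Z_0$.
\end{itemize}
\end{prop}

\begin{proof}
(a) Put $R(s)=\prod_jR_j(s)$, so that $R(s)\si(\phi)=\si(\phi+ns)$. For small
$c$ the element $R(2c)S_\ell(-c)$ is positive. If $|f''|\le c$ then
$f+c\ell^2/2$ is convex, so
$e^fU(\phi)\subset S_\ell(-c)U(\phi)\subset U(\phi-2nc)$. Larger $f$ are
handled by subdividing. By Fourier inversion and the product formula for
flows, the flow of a general $h$, together with its action, is a limit on
compact sets of products of ridge flows with total norm at most $\|h\|+o(1)$.
By (S2) the corresponding images of a compactly supported object become
arbitrarily close to its image under $e^h$. This gives the first inclusion.
The second follows by applying the first to the inverse.

Let $\K^\si$ consist of the compactly supported objects which are finite for
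all $g\si$. By (a), $g\si$ is adjacent to $\si(\phi)$ for an open set of $g$.
So $\K^\si$ is closed under all the truncations, by Lemma \ref{formal}(b) and
Corollary \ref{lin}. It is closed under smooth ridge operators by Proposition
\ref{stair}. For $X\in\K^\si$, Corollary \ref{lin} and (i) show that
$F(g)=\chi_{g\si}(X)$ is a sum of two vectors with weights $\pm(1,\ldots,1)$
for the diagonal torus. This proves (d) on $\K^\si$. A root vector of
$\mathfrak{su}(n)$ would produce a weight with an entry $\pm2$, so it kills
both vectors. Thus $\chi_{u\si}=\chi_\si$ on $\K^\si$ for
$u\in\mathrm{SU}(n)$. Now (a) and Lemma \ref{formal}(c) give (b), first for
$u$ near $1$ and then for all $u$.

Suppose $X\in\K^\si$ lies in a window of length $w\le\pi/2$. Then
\[
|Z_0(X)|\le m(X)\le(1+Cw)|Z_0(X)|.
\]
Let $f$ be a ridge function with $\|f\|=c$ small. By Proposition \ref{stair},
$Z_0(e^uX)+Z_0(e^vX)$ depends only on $u+v$. So $s\mapsto Z_0(e^{sf}X)$ is
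midpoint affine. Fix a small convex quadratic $q(\ell)$. For
$|s|\le\|q\|/c$, and any $\psi$ whose heart contains $e^{\pm q}X$, the same
proposition gives $|e^{sf}X|_\psi\le|e^qX|_\psi+|e^{-q}X|_\psi=2\chi_\psi(X)$.
Hence $Z_0(e^{sf}X)$ is affine in $s$, and $Z_0(e^fX)=(1+O(c))Z_0(X)$. Cutting
an arbitrary $X\in\K^\si$ into windows of length $c$ gives
$m(e^fX)\le(1+Cc)m(X)$. Taking products and limits as in (a) proves the two
bounds in (c) on $\K^\si$.

Finally, cut a bounded tame object into the windows
$(\psi+j\pi/4,\psi+(j+1)\pi/4]$. Each piece $X$ lies at distance at least
$\pi/4$ from both ends of the heart $A$ of some $\si(\psi+k\pi/2)$. Let $\la$
be the length on $A$. Factor $T^\de$ as $X\ra G\ra X$ with $G\in\K^\si$. By
truncating, we may take $G$ in the same window as $X$. Let $I$ be the image in
$A$ of $G\ra X\ra G$. Then $I\in\K^\si$ lies in this window, it is a
subquotient of $X$, and $T^{2\de}:X\ra X$ factors through it. So
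$m(I)\le C\la(I)\le C\la(X)\le Cm(X)$. Lower semicontinuity gives (c). Hence
$\K^\si$ contains every compactly supported object of finite mass, and (d)
follows.
\end{proof}

\subsection{Adding two $t$-structures}

Suppose that $\si$ is given on $\D_k$. For $k=0$ take the standard
$t$-structure and the length of modules. Put $n=k+1$, and regard $X\in\D_n$ as
a sheaf on the $x_n$-line with values in $\D_k$, with stalks $X^y$, its
\emph{slices}. There is a $t$-structure for which taking slices is $t$-exact.
Convex ridge operators in $z_1,\ldots,z_k$ or in $x_n$ act slice by slice.
Those in $\xi_n$ are convolutions, given by compactly supported cohomology
along $\R$ shifted by $[1]$. So all of these have amplitude $[-1,0]$, and
their inverses have amplitude $[0,1]$. By Lemma \ref{hull} and \eqref{tame},
truncation preserves compactly supported tame objects. Lemma \ref{formal}(d)
now gives a weighted $t$-structure $\rho$ on $\D_n$ which, on tame objects, is
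computed slice by slice and has length $\int\la(X^y)\,dy$. Objects of $\K$ are
finite by (ii).

For $n=1$ this is the standard $t$-structure, and Theorem \ref{slicing} is
clear. So let $k\ge1$, and put $\rho(a,b)=R_1(a)R_n(b)\rho$. This increases
with $a$ and $b$, and adding $\pi$ to either gives the shift $[1]$. Thus
$\rho_1=\rho(\hp,0)$ and $\rho_2=\rho(0,\hp)$ lie between $\rho$ and
$\rho[1]$. Let $\K_3$ consist of the compactly supported objects which are
finite for $\rho$, $\rho_1$ and $\rho_2$.

\begin{prop}
\label{sum}
There is a weighted $t$-structure $\si'$, canonically determined by
$\rho,\rho_1,\rho_2$, with $\rho\le\si'\le\rho[1]$, whose truncations preserve
$\K_3$. On $\K_3$,
\[
\chi_{\si'}=\chi_{\rho_1}+\chi_{\rho_2},\qquad
|\cdot|_{\si'}\le|\cdot|_{\rho_1}+|\cdot|_{\rho_2}.
\]
Among compactly supported tame objects, $U_1\cap U_2\subset U'$ and
$V_1\cap V_2\subset V'$.
\end{prop}

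\begin{proof}
Put $\chi=\chi_{\rho_1}+\chi_{\rho_2}$, and let $A$ be the heart of $\rho$. An
object $Y\in A$ has $\rho_i$-cohomology only in degrees $0$ and $1$. The
functor $H^0_i$ preserves monomorphisms, and $H^1_i$ preserves epimorphisms.
Fix $E\in A\cap\K_3$, and $R$ with $|\xi|\le R$ on $\MS(E)$. Let $\mathcal S$
be the set of subobjects of $E$ which are finite for $\rho_1$ and $\rho_2$ and
supported in $\{|\xi|\le R\}$. By Lemma \ref{formal}(a),(b) it is closed under
sums and intersections. The function $\chi$ is modular on $\mathcal S$, and
bounded above by $\sum_i\la^0_i(E)$. Let $s$ be its supremum.

\emph{Step 1. The $Y\in\mathcal S$ with $\chi(Y)\ge s-1$ form a tight family.}
Their supports are bounded in $\xi$ and $x_n$, so only
$x'=(x_1,\ldots,x_k)$ is in question. Both $|Y|_\rho$ and $|Y|_{\rho_1}$ are
bounded, so $\int m(Y^y)\,dy$ is bounded by Proposition \ref{mass}(c). Suppose
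$T^N$ kills $E$. Take a smooth $0\le f\le N$ supported in $(-2,2)$, with $f=N$
near $[-1,1]$. For $c\in\Z^k$ let $Y_c$ be the iterated cut-off of $Y$ by
$f(x_1-c_1),\ldots,f(x_k-c_k)$. The sum of the $Y_c$ over a box in a coset of
$5\Z^k$ is an iterated cut-off by ridge functions of bounded norm. So
$\sum_c|Y_c|_\rho$ is bounded, by Proposition \ref{mass}(c).

After translation the $Y_c$ form a tight family. By Lemma \ref{faith}, for all
but $C(\de)$ values of $c$, the stalks of $Y$ with $x'\in c+[-1,1]^k$ are
killed by $T^\de$. Hence there is an open cube in the variables $x'$, of size
bounded in terms of $\de$ and containing the projection of $\MS(E)$, such that
$Y$ is killed by $T^{C\de}$ over its boundary. Let $W$ and $W'$ be the
preimages in $\R^n$ of its inside and its outside. Then $T^{C\de}:Y\ra Y$ is a
sum of two maps, factoring through $Y\ot\R_W$ and $Y\ot\R_{W'}$. The second
becomes zero when composed with the monomorphism $Y\ra E$, so it is zero. Now
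cut off in $\xi$ with a plateau containing $\{|\xi|\le R\}$. This shows that
$T^{C\de}$ factors through an object supported in a fixed compact set.

\emph{Step 2. There is a largest maximizer.} Take a monotone sequence $Y_j$ in
the family of Step 1. The lengths $\la_\rho(Y_j)$ converge. So by Lemma
\ref{faith}, the quotients between late terms are killed by arbitrarily small
powers of $T$. The union or intersection $Y$ is therefore tame, and the $Y_j$
become arbitrarily close to it. The $H^0_iY_j$ are subobjects of the finite
object $H^0_iE$, so their lengths converge to that of $H^0_iY$. The length of
$H^1_i$ is lower semicontinuous. Hence $Y\in\mathcal S$ and
$\chi(Y)\ge\limsup\chi(Y_j)$.

Choose $E_j\in\mathcal S$ with $\chi(E_j)\ge s-2^{-j}$. By modularity,
$\chi(E_j+\cdots+E_l)\ge s-2^{1-j}$. So $\bigcap_j\sum_{l\ge j}E_l$ is a
maximizer. Sums of maximizers are maximizers. So the union $E'$ of an
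increasing sequence of maximizers, whose $\rho$-lengths tend to the largest
possible value, is the largest maximizer. Put $E''=E/E'$.

\emph{Step 3. $E'$ is compactly supported and independent of $R$.} Let $\tau$
be a translation in $x$, and $I$ the image of a map $\tau E'\ra E''$. Since
$\tau E'$ is a maximizer in $\tau E$, we have $\chi(I)\ge0$. So the preimage
of $I$ in $E$ is a maximizer, and $I=0$. By \eqref{bayer} and Lemma
\ref{hull}, $E'$ satisfies the same convex bounds on $\xi$ as $E$. It is
therefore the largest maximizer for every admissible $R$. The argument now
applies to all translations $\tau$, and shows that $\MS(E')$ lies in the
convex hull of $\MS(E)$.

\emph{Step 4.} By the same image argument, the objects $E'$ and $E''$, for
varying $E$, form a torsion pair in $A\cap\K_3$. On the tilted heart, generated
by the $E'$ and $E''[1]$, we have $\chi\ge0$. Also
$\chi(E')\le\sum_i\la^0_i(E)$ and $-\chi(E'')\le\sum_i\la^1_i(E)$. This gives
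the stated inequality, and with it the last hypothesis of Lemma
\ref{formal}(d). The objects used to verify (iii) below show that $\chi\ne0$.
So we obtain $\si'$.

The image of a map from a compactly supported tame object of
$A\cap U_1\cap U_2$ to some $E''$ lies in $\K_3\cap U_1\cap U_2$. If nonzero,
it would be a subobject of $E''$ with $\chi>0$, which is impossible. This
gives the first inclusion, and the second is dual.
\end{proof}

\subsection{Proof of Theorem \ref{slicing}}

We show that $\si'[-1]$ has the required properties in dimension $n=k+1$.
Property (iv) holds because the construction is canonical. Property (ii)
follows from Proposition \ref{sum}, Fubini's theorem and the identity
\[
\sin(\th-\hp)\sin\al+\sin\th\sin(\al-\hp)=\sin(\th+\al-\pi).
\]

For (i), canonicity gives $R_j(\pi)\si'=\si'[1]$ for all $j$, and
$R_j(s)\si'=R_1(s)\si'$ for $j\le k$. It remains to compare $j=1$ and $j=n$.
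Put $\rho_3=\rho(\hp,\hp)$. The inclusions in Proposition \ref{sum} give
$\si'\le\rho_3\le\si'[1]$. So the category $\K_4$ of objects of $\K_3$ which
are finite for $\rho_3$ is closed under the truncations of $\si'$. It is
invariant under $R_1(\hp)$ and $R_n(\hp)$. Both $R_1(\hp)\si'$ and
$R_n(\hp)\si'$ have Euler characteristic $\chi_{\rho_3}-\chi_\rho$ on $\K_4$.
Further,
\[
R_1(\hp)\si'\le R_1(\hp)\rho_3=\rho_2[1]\le R_n(\hp)\si'[1],
\]
and similarly with $1$ and $n$ exchanged. By Lemma \ref{formal}(c) the two are
equal. Call them $\si^+$.

Let $\K_*$ consist of the compactly supported objects which are finite for
$g\si'$ for all $g\in H_1\cup H_n$. Let $0<s<\hp$ and $i,j\in\{1,n\}$. For
$g\in H_j$ near $R_j(3\pi/4)$ we have
$R_i(s)\si'\le\si^+\le g\si'\le\si'[1]$, so $g\si'$ is adjacent to
$R_i(s)\si'$. By Lemma \ref{formal}(b) and Corollary \ref{lin}, the
truncations of $R_i(s)\si'$ preserve $\K_*$. By Corollary \ref{lin} and
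$R_i(\pi)\si'=\si'[1]$, its Euler characteristic on $\K_*$ is
$\cos s\,\chi_{\si'}+\sin s\,\chi_{\si^+}$. This does not depend on $i$, so
Lemma \ref{formal}(c) proves (i).

For (iii), let $\Pi=\Pi'\times l$ have phase in $(\pi,2\pi)$. By (i) we may
assume that the phases of $\Pi'\subset\C^k$ and $l\subset\C$ both lie in
$(\hp,\pi)$. Then $l$ is transverse to the lines $x_n=$ const and $\xi_n=$
const. So the slices of a small cut-off of $\cO_\Pi$, in either direction, are
small cut-offs of $\cO_{\Pi'}$. By induction, $(\cO_\Pi)_h$ lies in the hearts
of both $\rho_1$ and $\rho_2$. By Proposition \ref{sum} it lies in the heart
of $\si'$. \qed

\section{Finite volume and characteristic cycles}
\label{s5}

\subsection{Local phases}

\begin{dfn}
For $X\in\D$ and $z\in\C^n$, let $\th^-(X,z)$ be the supremum of the $\phi$
for which there is a closed ball $B$ about $z$ with $X_h\in U(\phi)$ for all
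sufficiently $C^\iy$-small $h\ge0$ supported in $B$. Define $\th^+(X,z)$ as
the corresponding infimum, using $V(\phi)$. We say that $X$ has \emph{phases in}
$[a,b]$ on a set if $\th^-\ge a$ and $\th^+\le b$ there. This condition is
preserved by extensions.
\end{dfn}

\begin{lem}
\label{local}
\begin{itemize}
\item[(a)] Let $h\ge0$ have compact support. If $\th^-(X)>\phi$ on $\supp h$,
then $X_h\in U(\phi-\|h\|)$. If $\th^+(X)<\phi$ on $\supp h$, then
$X_h\in V(\phi+\|h\|)$.
\item[(b)] If $X\in U(\phi)$ then $\th^-(X)\ge\phi$. If $\Hom(G,X[1])=0$ for
all tame $G\in U(\phi)$ supported near $z$, then $\th^+(X,z)\le\phi$.
\item[(c)] $\th^\pm(X,z)$ are invariant under graded symplectic germs whose
derivative at $z$ lies in $\mathrm{SU}(n)$. For a graded Lagrangian germ $L$,
both $\th^\pm(\cO_L,z)$ equal its phase at $z$.
\end{itemize}
\end{lem}

\begin{proof}
(a) Subdivide the isotopy into steps of duration $\ep$, and split each step by
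a fixed fine partition of unity. By (S2), $X_h$ is an iterated extension of
objects $e^a(X_k)$, where $k$ has small support and size $O(\ep)$, and $e^a$
moves windows by at most $\|h\|+O(\ep)$. The strict inequality absorbs the
error.

(b) The first claim follows from Proposition \ref{mass}(a). For the second,
$\Hom(G,X_h)=\Hom(G',X[1])$ with $G'=\cone((e^h)^{-1}G\ra G)$. This is
supported in $\supp h$, and lies in $U(\phi)$ if $G\in U(\phi+\|h\|)$.

(c) A germ tangent to the identity is the germ of a flow $\varphi_h$ with
$\|h\|$ arbitrarily small. Now use Proposition \ref{mass}(a),(b) and Theorem
\ref{slicing}(i),(iii).
\end{proof}

The following inequality is our interior estimate. Let $g,k\ge0$ be autonomous,
with $g=\eta=\sup g$ near $\supp k$. There are triangles
$X_g\ra X_{g+k}\ra X_k$ and $X_k\ra X_{g+k}\ra e^kX_g$, and the composite
$X_{g+k}\ra X_k\ra X_{g+k}$ is $T^\eta$. So for every $\psi$,
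\begin{equation}
\label{interior}
\la^0_\psi(X_k)\le|X_{g+k}|_\psi^\eta+\la^1_\psi(X_g)+\la^{-1}_\psi(e^kX_g).
\end{equation}

\begin{lem}
\label{dens}
Suppose $X$ has phases in $[a,b]$ on $B(z,r)$, with $b-a<\pi$, and
$z\in\MS(X)$. Then there is $0\le h\le r^2$ supported in $B(z,r)$, with
$\|h\|\le1$, such that $X_h$ is not killed by $T^{cr^2}$ and
$|X_h|_0\ge cr^{n+2}$. Here $c>0$ depends only on $n$ and $b-a$.
\end{lem}

\begin{proof}
Rescale to $r=1$. Choose $g,k$ as above, with $k=\sup k>0$ near $z$, so small
that all objects in \eqref{interior} lie in the heart of one $\si(\psi)$. If
$T^\eta$ killed $X_{g+k}$, then $X_k$ would have length zero. It would then
vanish, and $z\notin\MS(X)$. So take $h=g+k$ and apply Lemma \ref{faith}.
\end{proof}

\subsection{Volume}

\begin{dfn}
For a compactly supported $Y$ of finite mass, put
$\vol(Y)=\sup_\ep m(Y/T^\ep)/\ep$. By subadditivity this is also the limit as
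$\ep\ra0$. If $T^t$ kills $Y$ then $m(Y)\le t\vol(Y)$. We say that $X$ has
\emph{finite volume} on an open set $W$ if $X_h$ has finite mass and
$\vol(X_h)<\iy$ for all $h\ge0$ compactly supported in $W$. This is a local
condition, by the proof of Lemma \ref{local}(a) and Proposition \ref{mass}(c).

We call $X$ \emph{regular} on $W$ if it has finite volume, and $\MS(X)\cap W$
lies in a relatively closed, countably $n$-rectifiable set $\Si$ which is
\emph{lower regular}. The last condition means that some Radon measure $\nu$
has $\nu(B(z,r))\ge r^n$ for $z\in\Si$ and all small $r$, locally uniformly in
$z$. It implies that the Hausdorff measure $\cH^n$ is locally finite on $\Si$.
Regular objects are closed under cones, and include the $\cO_L$.
\end{dfn}

If $0\le k\le1$ and $k=1$ near $\supp h$, then $X_h/T^\ep=(X_{\ep k})_h$. So
\begin{equation}
\label{volk}
\vol(X_h)\le C\liminf_{\ep\ra0}m(X_{\ep k})/\ep\qquad\text{if $\|h\|\le1$.}
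\end{equation}

\begin{lem}
\label{meas}
{\rm(a)} If $Y$ is compactly supported with $\vol(Y)<\iy$, and $N(x)$ is the
number of bars of $Y_x$, then $\int N(x)\,dx\le C\vol(Y)$.

{\rm(b)} If $X$ has finite volume on $W$ and $W'\Subset W$, there is a finite
measure $\mu_X$ with $\vol(X_h)\le\mu_X(\supp h)$ for all $h\ge0$ supported in
$W'$ with $\|h\|\le1$. For such $h$, both $m(X_h)$ and $|X_h|_g$ are at most
$C(g)\sup h\cdot\mu_X(\supp h)$.
\end{lem}

\begin{proof}
Let $r$ be a large fixed multiple of $\sqrt\ep$. Choose periodic functions
$0=a_0\le a_1\le\cdots\le a_C=\ep$ at scale $r$, with small norms, such that
each $a_j-a_{j-1}$ is a sum of well separated bumps. This writes $Y/T^\ep$ as
an extension in $C$ steps of sums of objects $Y_i$, each supported in a ball
$B(z_i,Cr)$. The $j$th step is killed by $T^{2\ep}$. So it is a summand of
$\cone(e^{a_{j-1}}\ra e^{a_j})$ applied to $Y/T^{2\ep}$. Hence
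$\sum_im(Y_i)\le C\ep\vol(Y)$.

(a) The image of $T^{\ep/2}$ on $H^*(Y_x/T^\ep)$ has length at least
$\ep\,b_\ep(Y_x)$. By subadditivity, its length is at most
$C\ep\sum_ib_{\ep/C}((Y_i)_x)$. By Lemma \ref{faith} and dilation,
$b_{\ep/C}((Y_i)_x)\le Cr^{-n-2}m(Y_i)$, and it vanishes for $x$ outside a
ball of radius $Cr$. Integrate, and let $\ep\ra0$.

(b) Take $Y=X_k$, with $k=\sup k>0$ near $\overline{W'}$. For small $\ep$, the
object $X_h/T^\ep$ is a summand of $(Y/T^\ep)_h$. So its mass is at most
$C\sum m(Y_i)$, summed over the balls meeting $\supp h$. Let $\mu_X$ be a weak
limit point of $C\ep^{-1}\sum_im(Y_i)\de_{z_i}$. The last claim follows from
(a), applied to $g^{-1}X_h$.
\end{proof}

\subsection{The characteristic cycle}

We use standard geometric measure theory \cite{Fe} without comment. Write
$\Si_x$ for the intersection of $\Si$ with the fibre over $x$.

\begin{lem}
\label{fv}
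Suppose $X$ has finite volume on $W$, and is supported in a relatively closed
set $\Si$ on which $\cH^n$ is locally finite. For almost all $x$, the set
$\Si_x$ is discrete, and each $z\in\Si_x$ has a finite-dimensional graded
vector space $P_z$ with the following property. If $0\le h\le1$ equals $1$
near $z$ and $0$ near the rest of $\Si_x$, then
$(X_{\ep h})_x\cong P_z\ot\La_0/T^\ep$ for small $\ep$. For compact
$K\subset W$, the function $\sum_{z\in\Si_x\cap K}\dim P_z$ is integrable. For
all $h\ge0$ in $C^\iy_c(W)$,
\begin{equation}
\label{fveq}
\lim_{\ep\ra0}\ep^{-1}\chi_{\mathrm{id}}(X_{\ep h})
=\int\sum_{z\in\Si_x}\chi(P_z)h(z)\,dx.
\end{equation}
The same holds for $\chi_g$, using the images of the fibres under $g$.
\end{lem}

\begin{proof}
Discreteness is Eilenberg's inequality. Let $Y=X_k$, where $k=\sup k>0$ on the
region considered, so that $Y_{\ep h}=X_{\ep h}\op X_{\ep h}[1]$. Let $N(x)$
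be as in Lemma \ref{meas}(a). By (S2), for small $\ep$ the stalk
$(Y_{\ep h})_x$ depends only on the germ of $h$ along the fibre of $\MS(Y)$
over $x$. So for $h$ as in the statement, and for different $z$, these stalks
are independent summands of $Y_x/T^\ep$. For small $\ep$, the latter is a sum
of $2N(x)$ shifts of $\La_0/T^\ep$. This gives $P_z$, with
$\sum\dim P_z\le N(x)$. It does not depend on $\ep$, because
$(X_{\ep h})_x/T^{\ep'}\cong(X_{\ep'h})_x\op(X_{\ep'h})_x[1]$ for
$\ep'\ll\ep$.

Next suppose that $0\le h,h'\le1$ have disjoint supports, with $h+h'=1$ outside
a compact set $S$. The map $Y_{\ep h}\op Y_{\ep h'}\ra Y/T^\ep$ has a cone
with $|\cdot|_{\mathrm{id}}\le C\ep(\mu_X(S)+o(1))$. So the length of
$(X_{\ep h})_x$, divided by $\ep$, is bounded by $N(x)$ plus a function whose
integral is at most $C\mu_X(S)+o(1)$. Off the projection $S'$ of $\Si\cap S$,
the integrands in \eqref{fveq} converge pointwise. Thus \eqref{fveq} holds for
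$h$ up to an error $C\mu_X(S)+C\int_{S'}N$.

For general $h$, choose a fine grid of cubes whose walls are null for $\mu_X$
and $\cH^n|_\Si$. Approximate $h$ from below by $\sum c_ih_i$, where $c_i$ is
its minimum on the $i$th cube, and $h_i$ is supported in that cube and equals
$1$ except near the walls. Lemma \ref{meas}(b) bounds the resulting change in
the left side of \eqref{fveq}. All errors tend to zero as we shrink first the
neighbourhood of the walls, and then the cubes.
\end{proof}

\begin{prop}
\label{cycle}
An object $X$ regular on $W$ has a closed Lagrangian locally integral current
$\CC(X)$ on $W$, carried by $\MS(X)$. It is additive on triangles and
covariant under graded symplectomorphisms, and $\CC(\cO_L)=L$. For $h\ge0$ in
$C_c^\iy(W)$,
\begin{equation}
\label{cceq}
\lim_{\ep\ra0}\ep^{-1}Z_0(X_{\ep h})=\CC(X)(h\,\Om_0).
\end{equation}
If $X$ has phases in $[a,b]$ with $b-a<\pi$, then so do the oriented tangent
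planes of $\CC(X)$, modulo $2\pi$, and its support is $\MS(X)$.
\end{prop}

\begin{proof}
Almost every $z\in\Si$ lies on a $C^1$ $n$-manifold whose complement has
$\nu$-measure $o(r^n)$ in $B(z,r)$. By lower regularity, $\Si\cap B(z,r)$ then
lies within $o(r)$ of its tangent plane $\Pi$. Suppose that $\Pi$ is
transverse to the fibre and that $P_z$ is defined. Rescale $B(z,r)$ to the
unit ball, so that $\Si$ is within $\eta=o(1)$ of $\Pi$. A cut-off of a fixed
small height $\kappa$, with plateau about the origin, then has stalk
$P_z\ot\La_0/T^\kappa$.

If $\Pi$ is not Lagrangian, some linear function vanishes on $\Pi$ and has
Hamiltonian vector outside $\Pi$. A cut-off multiple of this function moves
$\Si$ off a fixed ball about the origin. Its values on $\Si$ are $O(\eta)$ and
are preserved by its flow, so we may truncate it to size $O(\eta)$. Thus $X$
is $O(\eta)$-close to an object with no support in this ball, and $P_z=0$.

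If $\Pi$ is Lagrangian, make it the zero section. Cut off by a function of
$\xi$ alone, of height $\kappa$, and apply (S4). This shows that, on a fixed
ball, $X/T^\kappa$ is $O(\eta)$-close to $\cO_\Pi\ot P_z/T^\kappa$. So in any
other graded symplectic coordinates with fibre transverse to $\Pi$, the space
$P_z$, if defined, changes only by the same Maslov shift as it does for
$\cO_\Pi$. Hence the oriented plane with multiplicity $\chi(P_z)\Pi$ is
independent of coordinates.

Each Lagrangian plane is transverse to the fibres for some $R_I$. By the area
formula and Lemma \ref{fv}, the planes $\chi(P_z)\Pi$ therefore define a
locally rectifiable current $\CC(X)$, and \eqref{fveq} says that
\[
\ep^{-1}\chi_g(X_{\ep h})\ra\CC(X)(h\,g_*dx).
\]
The forms $g_*dx$ span the constant primitive $n$-forms. This proves
additivity. Theorem \ref{slicing}(ii) gives \eqref{cceq}.

We show that $S=\CC(X)$ is closed. Let $\al=g_*dx$, and let $k\ge0$ be affine
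near $\supp h$. For small $t$, the object $e^{tk}(X_{sh})$ is a translate of
$X_{sh}$. So the two filtrations of $\cone(X\ra e^{tk}e^{sh}X)$ give
$\chi_g((e^{sh}X)_{tk})=\chi_g(X_{tk})$. Differentiate in $t$ and then in $s$,
using covariance. Writing $v_h$ for the Hamiltonian vector field and
$\iota_h$ for contraction with it, we get
\[
S\bigl((v_hk)\al+k\,d\iota_h\al\bigr)=0.
\]
By linearity this holds for all $h$ with small support and all affine $k$. The
case $k=1$ is $S(d\iota_h\al)=0$. Apply this with $hk$ in place of $h$ and
subtract:
\[
S\bigl(dh\wedge\iota_k\al+dk\wedge\iota_h\al-(v_hk)\al\bigr)=0.
\]
Expanding $\iota_k\iota_h(\om\wedge\al)=0$ shows that the last two terms add up
to the first, modulo $\om$. Hence $\partial S(h\,\iota_k\al)=0$. The forms
$\iota_k\al$ span the primitive $(n-1)$-forms, and $\partial S$ kills
multiples of $\om$ because $S$ is Lagrangian. So $\partial S=0$.

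If $X$ has phases in $[a,b]$, then $\chi_\psi(X_{\ep h})\ge0$ for
$b-\pi<\psi<a$ and small $\ep$. With \eqref{cceq}, this bounds the phases of
$S$. If $S=0$ near $z$, then $m(X_{\ep k})=o(\ep)$ for $k$ supported near $z$.
By \eqref{volk} the cut-offs near $z$ vanish, so $z\notin\MS(X)$.
\end{proof}

\subsection{A regularity theorem}

\begin{thm}
\label{reg}
For open sets $W'\Subset W$ there is $\eta>0$ with the following property. Let
$F\ra X\ra F'$ be morphisms, with $F,F'$ regular on $W$, such that on $W$
\[
\th^-(\cone(F\ra X))>\phi-\tfrac1{10},\qquad
\th^+(\fib(X\ra F'))<\phi+\tfrac1{10}.
\]
\begin{itemize}
\item[(a)] If $X$ is $\eta$-close to an object $G$ regular on $W$, then it has
finite volume on $W'$, with bounds depending only on $F,F',G$.
\item[(b)] If $X$ has finite volume on $W'$, then it is regular there. Put
$\mu=\mu_F+\mu_{F'}$. The part of $\CC(X)$ in $W'$ whose phase differs from
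$\phi$ by more than $\pi/3$, modulo $2\pi$, has mass at most $C\mu(W')$. For
$h$ supported in $W'$ with $\|h\|\le1$, we have
$\vol(X_h)\le C(\|\CC(X)\|+\mu)(W')$.
\end{itemize}
\end{thm}

\begin{proof}
Let $\psi$ be either of $\phi-\hp\pm\frac\pi4$. By Lemma \ref{local}(a) and the
long exact sequences, for $\|a\|,\|h\|\le\frac1{10}$ we have
\begin{equation}
\label{off}
\la^j_\psi(e^aX_h)\le\la^j_\psi(e^aF_h)+\la^j_\psi(e^aF'_h)
\qquad\text{for all $j\ne0$.}
\end{equation}

(a) Choose small $g,k$ supported in $W$ as in \eqref{interior}, with
$k=\sup k>0$ near $\overline{W'}$. This fixes $\eta$. Then
$|X_{g+k}|^\eta_\psi\le|G_{g+k}|_\psi$. So \eqref{interior} and \eqref{off}
bound $|X_k|_\psi$. The same holds for any smaller multiple of $k$, so these
cut-offs have finite mass. Now $X_k$ is an iterated extension of the objects
$e^{jk/N}X_{k/N}$ for $0\le j<N$. Their Euler characteristics add up to
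$\chi_\psi(X_k)$. By \eqref{off} and Lemma \ref{meas}(b), their lengths in
nonzero degrees are $O(1/N)$. So their masses have a sum which is bounded
independently of $N$. By Proposition \ref{mass}(c), $m(X_{k/N})=O(1/N)$. Now
use \eqref{volk}.

(b) Let $\Si_0$ be a closed, rectifiable, lower regular set containing the
supports of $F$ and $F'$. Off $\Si_0$, the object $X$ has phases in
$[\phi-\frac1{10},\phi+\frac1{10}]$. By Lemmas \ref{dens} and \ref{meas}(b),
$\mu_X(B(z,r))\ge cr^n$ when $z\in\MS(X)$ and the ball misses $\Si_0$. If
$B(z,r/2)$ meets $\Si_0$, we use the lower regularity of $\Si_0$ instead. So
$\Si=\Si_0\cup\MS(X)$ is lower regular.

Let $\Si_u$ be the purely unrectifiable part of $\Si$ in a small ball disjoint
from $\Si_0$. Hovila \cite{Ho} proves that a purely unrectifiable set of
finite $\cH^n$ measure has null projection to almost every Lagrangian plane.
So there is a unitary $g$, close to $R_1(\phi-\hp)$, such that $\Si_u$ has
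null projection along the fibres for every $gR_I$. Small cut-offs of $X$ in
the ball lie well inside the heart of $g\si$. So
$h\mapsto\lim\ep^{-1}\chi_{g\si}(X_{\ep h})$ is a positive measure. By Theorem
\ref{slicing}(ii) and \eqref{fveq}, it vanishes on $\Si_u$. By \eqref{volk}
and Lemma \ref{dens}, it gives measure at least $cr^n$ to small balls centred
on $\MS(X)$, so it dominates $c\,\cH^n|_{\MS(X)}$. Thus $\cH^n(\Si_u)=0$, and
$X$ is regular.

For $0\le h\le1$, inequality \eqref{off} gives
\[
0\le|X_{\ep h}|_\psi\le\chi_\psi(X_{\ep h})+C\ep\,\mu(\supp h).
\]
Divide by $\ep$ and use \eqref{cceq}. With \eqref{volk}, this is the volume
bound. It also gives $\sin(\th-\psi)\|\CC(X)\|\ge-C\mu$ as measures, where
$\th$ is the phase of $\CC(X)$. Where $\th$ differs from $\phi$ by more than
$\pi/3$, one of the two values of $\psi$ has
$\sin(\th-\psi)\le-\sin\frac\pi{12}$. This gives the mass bound.
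\end{proof}

\section{Darboux charts for the Fukaya category}
\label{s6}

\subsection{Input from Floer theory}
\label{s61}

We work in the $\Z$-graded theory over $\La_0$, as in \cite[\S12]{AJ} but with
real coefficients. Our conventions are such that, for graphs of $df$ and $dg$,
a critical point of $g-f$ has degree equal to its Morse index. We use the
following facts.
\begin{itemize}
\item[(F1)] A finite set of pairwise transverse branes has a unital filtered
$A_\iy$ category, independent of choices up to homotopy equivalence
\cite{FOOO,AJ,Fu1}. For $P\ne Q$ the complex $CF(P,Q)$ is free on $P\cap Q$.
The complex $CF(P,P)$ has a minimal model on $H^*(P;\La_0)$. The operations
count $J$-holomorphic polygons with weight $T^{\text{area}}$, with insertions
of bounding cochains, which have positive valuation. Taking a colimit gives a
category for any countable set of pairwise transverse branes.
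\item[(F2)] An exact isotopy $P_t$, with Hamiltonian $H_t$, transports brane
structures and gives an isomorphism $u\in HF^0(P_0,P_1)\ot\La$. It counts discs
with moving boundary condition, weighted by topological energy. It is
invariant under homotopy, multiplicative under concatenation, and defined over
$\La_0$ when $H>0$. Adding a constant $c$ to $H$ multiplies it by $T^c$. See
\cite[Th.~G, \S5.3]{FOOO}, \cite{FOOO2}, \cite[\S15]{Fu1} and \cite{Fu2}.
\item[(F3)] A point $p\in P\cap Q$ gives generators of $CF(P,Q)$ and
$CF(Q,P)$. Modulo positive powers of $T$, their product is $\pm$ the point
class of $P$. This is the contribution of the constant triangle at $p$.
\end{itemize}

For a brane $L$, fix a Weinstein neighbourhood. For a function $f$ on $L$ with
small Lipschitz constant, the graph $L_f$ of $df$ lies well inside it. Enlarge
$\mathbb L$ to a countable pairwise transverse set which contains, with each
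brane $L$, its images under a dense set of Hamiltonian isotopies, and the
$L_f$ for a $C^\iy$-dense set of such $f$. Let $\F$ be the resulting category.
Let $\cC$ be the category of $\F$-modules with values in $\D_0$. For branes,
$\Hom_\cC(P,Q)$ is $CF(P,Q)$, and the objects $P/T^c$ are tame and generate
$\cC$.

The $L_f$ have no morphisms of negative degree between them, and their
morphisms of degree zero are torsion-free. So the elements in (F2) define a
homotopy coherent functor $f\mapsto L_f$ on the ordered set of these
functions, which is equivariant for adding constants. The objects $L_f$ and
$L_g$ are $2\sup|f-g|$-close. Taking colimits from below extends the functor
to all $f$ with small Lipschitz constant. For smooth $f\le g$ we again call
$\cone(L_f\ra L_g)$ a \emph{lens}, and define its sweep in $M$ as before.
Lenses are tame.

\begin{lem}
\label{diag}
Let $P=L_f$ and $Q=L'_{f'}$ be transverse smooth graphs. There is $c>0$ such
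that, for all $g$ sufficiently $C^2$-close to $f$, the cohomology of
$\Hom(Q,L_g/T^c)$ is free over $\La_0/T^c$ on $P\cap Q$. For two such functions
$g\le g'$ the continuation map is diagonal. Its entry at $p$ is a unit times
$T^a$, where $a$ is the change of action of the corresponding intersection
point. In particular $a=g'-g$ if this is constant near $p$. The same holds in
the other variable, and when both vary.
\end{lem}

\begin{proof}
By continuity we may assume that all the branes belong to $\F$. Choose small
disjoint discs in $Q$ about the points of $P\cap Q$. Consider a stable polygon
with one side on $Q$ and the others on graphs near $P$. By the monotonicity
lemma there is $c_1>0$ such that its area is at least $c_1$, unless it lies in
the Weinstein neighbourhood of $L$ and its side on $Q$ lies in one disc. In
that case all the relevant boundary conditions are exact, and its area is the
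signed sum of the actions at its corners. We may also assume that all bounding
cochains involved have valuation at least $c_1$.

Take $c=c_1/2$. Modulo $T^c$ the differential vanishes, and by the same
confinement the element $u$ is a combination of the $T^{(g'-g)(y)}y$ for
critical points $y$ of $g'-g$. So multiplication by $u$ is diagonal, with
entries $n_pT^a$ and $n_p\in\R$. The same is true of the reverse continuation
map, and the composite of the two is $T^s$ with $s<c$. So $n_p\ne0$.
\end{proof}

\begin{lem}
\label{mv}
\begin{itemize}
\item[(a)] A lens is orthogonal, on both sides, to any smooth graph disjoint
from its sweep. Two lenses with disjoint sweeps are orthogonal.
\item[(b)] For all $f,g$ with small Lipschitz constant,
$L_{\min(f,g)}\ra L_f\op L_g\ra L_{\max(f,g)}$ is an exact triangle.
\end{itemize}
\end{lem}

\begin{proof}
By uniform approximation, in (b) we may consider the square formed by the
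$L_{f+s_1h_1+s_2h_2}$ for $s_i\in\{0,1\}$, where $f,h_1,h_2$ are smooth and
$h_1,h_2\ge0$ have disjoint supports. We must show that its total cone is
killed by $\Hom(Q,-)$ for each brane $Q$. Let $(s_1,s_2)$ range over $[0,1]^2$.
After a small perturbation of $f$, transversality to $Q$ fails only when $s_1$
or $s_2$ lies in a closed null set. Cover these sets by finitely many
intervals, of total length $\de$. The corresponding strips together contribute
objects killed by $T^{C\de}$.

Cut the rest of $[0,1]^2$ into squares to which Lemma \ref{diag} applies. On
each of them, at every generator, at least one of the two continuation maps is
a unit. So the vertical map is an isomorphism on the kernels and cokernels of
the horizontal ones. The total cone therefore vanishes modulo $T^c$, and so it
vanishes. As $\de$ is arbitrary, (b) follows. The second claim of (a) is
proved in the same way, with one parameter moving each variable of $\Hom$. The
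first claim is the case of one parameter.
\end{proof}

\subsection{Charts}

Let $L\in\F$ and $q\in L$. Choose a smooth map $\pi:L\ra\R^n$ with $\pi(q)=0$
a regular value, and a small simplex $\Delta$ about $0$ in $(\R^n)^*$. The
regions $\{t<f(x)\}$, for Lipschitz $f$ with $df\in\Delta$, are the proper
nonempty open sets of the $\gamma$-topology on $\R^n\times\R$ for a simplicial
cone $\gamma$. By Lemma \ref{mv}(b) and continuity, $f\mapsto L_{f\circ\pi}$
is a $\cC$-valued cosheaf for this topology. It is equivariant for translation
in $t$. Sheaves for the $\gamma$-topology form a full subcategory of sheaves
on $\R^n\times\R$ \cite[Prop.~3.5.3, Prop.~5.2.3]{KS}. So after extending
scalars to $\D_0$, we get a colimit-preserving functor
$\cO(f)\mapsto L_{f\circ\pi}$ on the localizing subcategory of $\D$ generated
by these $\cO(f)$.

Restrict this functor to $\D(B)$, for a small ball $B$ about $0\in\C^n$. By
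Lemma \ref{mv}, it takes each lens to a sum of lenses, one near each point of
$\pi^{-1}(0)$, and lenses near different points are orthogonal. So the functor
splits. Let $\Phi:\D(B)\ra\cC$ be the summand at $q$. We identify $B$ with a
Darboux ball in $M$, using $\pi$ and the Weinstein neighbourhood, and call
$(B,\Phi)$ a \emph{chart}. The functor $\Phi$ takes lenses to the
corresponding lenses of $L$. So its right adjoint $\Psi$ preserves colimits.
The charts cover $M$, since $\F$ contains a dense set of Hamiltonian images of
a brane. Their images generate $\cC$, since a partition of unity writes each
$L/T^\ep$ as an extension of small lenses.

Write $X\sim X'$ near $z$ if $X/T^c\cong X'/T^c$ near $z$ for small $c>0$.
Small cut-offs near $z$ then satisfy $X_h\op X_h[1]\cong X'_h\op X'_h[1]$. So
$\MS$, $\th^\pm$, finite volume, regularity, the spaces $P_z$ and $\CC$ depend
only on the class of $X$ under $\sim$.

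\begin{thm}
\label{charts}
Let $(B_\al,\Phi_\al)$ and $(B_\be,\Phi_\be)$ be charts.
\begin{itemize}
\item[(a)] If $Q$ is a brane or a smooth graph, then $\Psi_\be Q$ is supported
on $Q$ in $B_\be$, and $\Psi_\be Q\sim\cO_Q$ near each point of $Q$.
\item[(b)] $\Phi_\al$ is fully faithful. If $G$ is compactly supported in
$B_\al$, the support of $\Psi_\be\Phi_\al G$ in $B_\be$ lies in $\MS(G)$.
\item[(c)] Near $p\in B_\al\cap B_\be$ we have
$\Psi_\be X\sim\varphi\,\Psi_\al X$ for all $X\in\cC$, where $\varphi$ is the
graded change of coordinates, acting by {\rm(S1)}.
\end{itemize}
\end{thm}

\begin{proof}
We begin with a remark. Suppose $Y\in\D$ is supported near $z$ in a smooth
Lagrangian $Q$. Then on a fixed neighbourhood of $z$, and for small $c$, we
have $Y/T^c\cong\cO_Q\ot V$ with $V\in\D_0$, naturally in $Y$. To see this,
make $Q$ the zero section and cut off by a function of $\xi$ of height $c$.
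The result is locally constant near the base point.

(a) The support is given by Lemma \ref{mv}(a) and (S3). Take a lens of small
constant height $\ep$ near a point of $Q$, whose sweep meets $Q$ only there,
transversely. By Lemma \ref{diag}, the morphisms from it to $\Psi_\be Q$ form
one copy of $\La_0/T^\ep$, in the same degree as for $\cO_Q$. Comparing with
the remark for $c\ll\ep$ gives
$V\op V[1]\cong\La_0/T^c\op\La_0/T^c[1]$. So $V\cong\La_0/T^c$.

(b) The functor $\Psi_\be\Phi_\al$ has a kernel. By Lemma \ref{mv}(a) and
(S3), its support in $B_\al\times B_\be$ lies in the graph of the change of
coordinates. This gives the claim about supports. Apply the remark to the
kernel, and evaluate on a lens of constant height near a point. By (a) we again
get $V\cong\La_0/T^c$. Thus
\begin{equation}
\label{kernel}
\Psi_\be\Phi_\al\sim\varphi\qquad\text{as kernels, near each point of the
graph.}
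\end{equation}

Consider a morphism between two kernels which are both $\sim$ the identity
near a point. Modulo $T^c$ it is multiplication by a scalar. If the scalar has
valuation zero, the morphism is invertible near the point. Otherwise it
vanishes on all objects which are supported near the point and killed by a
small enough power of $T$. For the unit $1\ra\Psi_\al\Phi_\al$ the second case
is impossible, since $\Phi_\al$ does not kill nonzero lenses. So the unit is
invertible.

(c) Let $G$ be a lens in $B_\be$ with sweep near $p$, and put $Y=\Phi_\be G$.
We claim that the counit $\kappa:\Phi_\al\Psi_\al Y\ra Y$ is invertible. By
(b), $\Psi_\al\kappa$ is invertible. The cone of $\kappa$ lies in the category
generated by the images of $\Phi_\al$ and $\Phi_\be$. So it suffices to show
that $\Psi_\be\kappa$ is invertible. By \eqref{kernel}, the dichotomy above
applies to it. Suppose that it vanishes on all thin lenses near $p$.

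Take transverse graphs $P,Q\in\F$ for the charts $\be,\al$ respectively,
meeting at a point $p'$ near $p$. For small $\ep$, let $P'\ra P/T^\ep$ and
$Q'\ra Q/T^\ep$ be small lenses of height $\ep$. Choose $Q'$ to have constant
height near $p'$, and $P'$ to have constant height near the sweep of $Q'$. The
generator $p'$ gives a map $P\ra Q/T^\ep[d]$, which lifts to $Q'[d]$ by Lemma
\ref{diag}. The dual generator gives a map $Q/T^\ep[d]\ra P/T^\ep[n]$. Its
restriction to $Q'[d]$ lifts to $P'[n]$ by Lemma \ref{mv}(a). By (F3) the
composite $P\ra Q'[d]\ra P'[n]$ is nonzero. Since $Q'$ is in the image of
$\Phi_\al$, the composite factors through $\kappa[n]$ for $Y=P'$.

On the other hand, consider objects supported near $p$ and killed by a small
power of $T$. On these, $\Hom(P,-)$ is a natural summand of a shift of
$\Hom(P'',-)$, for a larger lens $P''$ of $P$ in the chart $\be$. So
$\Hom(P,\kappa)=0$. This contradiction proves the claim.

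Thus lenses of $\be$ near $p$ lie in the image of $\Phi_\al$. For any $X$, the
cone of $\Phi_\al\Psi_\al X\ra X$ is right orthogonal to this image. So
$\Psi_\be X\cong\Psi_\be\Phi_\al\Psi_\al X$ near $p$, and (c) follows from
\eqref{kernel}.
\end{proof}

\section{Harder--Narasimhan filtrations and special Lagrangians}
\label{s7}

\subsection{Global truncations}

By Theorem \ref{charts}, each $X\in\cC$ has a closed support $\MS(X)\subset M$,
which is empty only if $X=0$. To define $\th^\pm(X,p)$, compose a chart with
an element of $\Sp$ so that at $p$ the complex structure is standard, $\Om$ is
a positive multiple of $\Om_0$, and gradings agree. By Lemma \ref{local}(c)
the result is independent of choices. By Proposition \ref{mass}(a), the flat
phases in such a chart differ from $\th^\pm$ by less than any given $\de$ on a
small enough ball. We then say that the chart has \emph{accuracy} $\de$.

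Call $X\in\cC$ \emph{regular} if it is regular in all charts and has phases in
a bounded interval. It then has a Lagrangian integral cycle $\CC(X)$ in $M$. A
brane $L$ is regular, with $\CC(L)=L$, and $\th^\pm(L)=\th_L$ along $L$.

Let $\cU(\phi)\subset\cC$ be generated under colimits and extensions by the
objects $\Phi G$ with $\th^-\ge\phi$, where $G$ is tame and compactly supported
in a chart. This is the aisle of a $t$-structure. Its right orthogonal
$\cV(\phi)$ is closed under filtered colimits.

\begin{lem}
\label{global}
\begin{itemize}
\item[(a)] If $X\in\cU(\phi)$ then $\th^-(X)\ge\phi$. If $X[1]\in\cV(\phi)$
then $\th^+(X)\le\phi$.
\item[(b)] If $\th^-(X)\ge a>b\ge\th^+(Y)$ on $M$, then $\Hom(X,Y)=0$.
\item[(c)] If $X$ is regular, then $X/T$ is tame.
\end{itemize}
\end{lem}

\begin{proof}
(a) In a chart of accuracy $\de$, the generators satisfy
$X_h\in U(\phi-\de-\|h\|)$ by Lemma \ref{local}(a). This condition passes to
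colimits and extensions. For the second claim, a tame $G\in U(\phi+\de)$
supported in the chart gives a generator, so Lemma \ref{local}(b) applies. Let
$\de\ra0$.

(b) Take $b<\phi<a$, and truncate: $X'\ra X/T^\ep\ra X''$ with
$X'\in\cU(\phi)$ and $X''\in\cV(\phi)$. By (a), $X''$ has phases in
$[\min(a,\phi+\pi),\phi+\pi]$, an interval of length less than $\pi$. It is
killed by $T^{2\ep}$. For small $\ep$, Lemma \ref{dens} gives $X''=0$. So
$X/T^\ep\in\cU(\phi)$, and hence $X[1]=\colim X/T^{N\ep}\in\cU(\phi)$. In the
same way, the $\cU(\phi)$-part of $Y/T^\ep$ has phases in
$[\phi,\max(b+\pi,\phi)]$, and so vanishes. Hence $Y[1]\in\cV(\phi)$.

(c) Cover $M$ by the interiors of compact sets $K_1,\ldots,K_l$ lying in
charts. Start with $Y_0=X/T^\ep$. Suppose $Y_{j-1}$ is regular and killed by
$T^t$, with $t=O(\ep)$. In the $j$th chart put $G=(\Psi Y_{j-1})_{tk}$, where
$0\le k\le1$ and $k=1$ near $K_j$. Then $\Phi G$ is tame and regular, and the
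natural map $\Phi G\ra Y_{j-1}/T^t=Y_{j-1}\op Y_{j-1}[1]$ is invertible near
$K_j$. Let $Y_j$ be its cone. Its support misses $K_j$, and lies within
$O(\ep)$ of that of $Y_{j-1}$. So $Y_l=0$ for small $\ep$. Working backwards,
all the $Y_j$ are tame. So $X/T^\ep$ is tame, and hence so is $X/T$.
\end{proof}

Fix $\phi$, and a regular object $X$. For $N\ge0$ truncate
$A_N\ra X/T^N\ra B_N$, with $A_N\in\cU(\phi)$ and $B_N\in\cV(\phi)$. This
factors $T^N:X\ra X$ through an object $X_N$, with triangles
\[
X\ra X_N\ra A_N,\qquad X_N\ra X\ra B_N.
\]
The maps $X/T^N\ra X/T^{N'}$ make these a direct system. Write
$X_\iy,A_\iy,B_\iy$ for the colimits. Then $X_\iy[1]=B_\iy\in\cV(\phi)$. By
Lemma \ref{global}(a), for $N\le\iy$,
\begin{equation}
\label{range}
\th^-(X_N)\ge\min(\th^-(X),\phi),\quad
\th^+(X_N)\le\max(\th^+(X),\phi),\quad\th^+(X_\iy)\le\phi.
\end{equation}

\begin{prop}
\label{obst}
$X_N$ is regular for all $N\le\iy$. For $N<\iy$ we have
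$[\CC(X_N)]=[\CC(X)]$.
\end{prop}

\begin{proof}
Fix finitely many pairs $W'\Subset W$ in charts of accuracy $\frac1{20}$, with
the $W'$ covering $M$. Theorem \ref{reg} applies to $X\ra X_N\ra X$ in each.
Truncation is $\La_0$-linear, so $X_N$ and $X_{N'}$ are $4|N-N'|$-close.
Starting from $X_0=X$ and taking steps of a fixed size, we see that every
$X_N$ with $N<\iy$ is regular. Its volume bounds are locally uniform in $N$.

Let $K=\cone(X_N\ra X_{N'})$ and $\de=N'-N$. In a chart,
$|Z_0(K_{sh})|\le C\de$, since $K$ is killed by $T^{C\de}$ and has bounded
volume. Integrating \eqref{cceq} along the flow of $h$ gives
$Z_0(K_{sh})=s\CC(K)(h\Om_0)+O(s^2)$. The same holds with $\chi_g$ and $g_*dx$
in place of $Z_0$ and $\Om_0$. Taking $s=\sqrt\de$ shows that $\CC(X_N)$ is
weakly continuous in $N$. These are integral cycles of locally bounded mass,
so their homology class is constant.

In particular, $\CC(X_N)(\Re e^{-i\phi}\Om)$ does not depend on $N$. By Theorem
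\ref{reg}(b), outside a part of bounded mass, the phase of $\CC(X_N)$ is
within $\frac\pi3+\frac1{20}<\hp$ of $\phi$. So the mass of $\CC(X_N)$ is
bounded independently of $N$. By Theorem \ref{reg}(b) again, so are the volumes
of its cut-offs. Lengths are lower semicontinuous under colimits, so $X_\iy$
has finite volume. Theorem \ref{reg}(b), applied to $X\ra X_\iy\ra0$, shows
that it is regular.
\end{proof}

\subsection{Proofs of the main results}

\begin{dfn}
Let $\G$ have the regular objects of $\cC$ as its objects, with morphisms
$\Hom_\cC(X,Y)\ot\La$. It is triangulated, and its zero objects are those
killed by a power of $T$. Since $\Hom_\G(P,Q)=HF(P,Q;\La)$ for branes, it
contains the derived Fukaya category of $\mathbb L$ as a full subcategory. A
\emph{model} of an object of $\G$ is any regular object isomorphic to it in
$\G$.
\end{dfn}

\begin{prop}
\label{split}
Let $X$ be regular with phases in $[a,b]$, and let $\phi\in[a,b]$. There is a
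triangle $X'\ra X\ra X''$ in $\G$, where $X'$ has phases in $[\phi,b]$, $X''$
has phases in $[a,\phi]$, and $[\CC(X)]=[\CC(X')]+[\CC(X'')]$.
\end{prop}

\begin{proof}
Take $X''=X_\iy$. Put $K=\fib(X_N\ra X_\iy)$, so that
$K[1]=\cone(A_N\ra A_\iy)\in\cU(\phi)$. We use cohomology for the aisle
$\cU(\phi)$, and put $D=H^1(K)$. The map $A_\iy/T\ra K[1]/T$ induces a
surjection from $H^0(A_\iy/T)$ onto $D/TD$. The colimit of $K$ over $N$ is
zero, and $A_\iy/T$ is tame by Lemma \ref{global}(c). So for large $N$ this map
is killed by $T^{1/2}$. Then $T^{1/2}D\subset TD$, and therefore $T$ is
surjective on $TD$.

Now apply the construction of $X_N$ to $K$, with $N=1$, and call the result
$X'$. The $\cV(\phi)$-part of $K/T$ is $(D/TD)[-1]$. So
$X'=\fib(K\ra(D/TD)[-1])$ has no cohomology above degree $1$, and
$H^1(X')=TD$. Hence $X'/T\in\cU(\phi)$. Small cut-offs of $X'$ are summands of
those of $X'/T$, so $\th^-(X')\ge\phi$. The other phase bounds follow from
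\eqref{range}. In $\G$ we have $X'\cong K$ and $X_N\cong X$, and Proposition
\ref{obst} gives the identity of classes.
\end{proof}

\begin{proof}[Proof of Theorem {\rm\ref{main}}]
By Lemma \ref{global}(b), there are no maps in $\G$ from an object with
$\th^-\ge a$ to one with $\th^+\le b<a$. We use this repeatedly.

Suppose $X$ has phases in an interval $[a,b]$ of length at most $\pi/4$. If
$X=0$ in $\G$, then $X[1]$ is a summand of some $X/T^N$. The proof of Lemma
\ref{global}(b) then puts $X$ in $\cU(a-\de)\cap\cV(b+\de-\pi)$ for all
$\de>0$, so $X=0$ in $\cC$. If instead $X\ne0$ in $\cC$, then by Proposition
\ref{cycle}, $\CC(X)$ is nonzero and has phases in $[a,b]$. So its mass is
comparable to $|Z(X)|$, and its class is not torsion. For a norm on
$H_n(M;\R)$, we conclude that
\begin{equation}
\label{supp}
\arg Z(X)\in[a,b],\qquad c\le\|[\CC(X)]\|\le C|Z(X)|,
\end{equation}
where $c,C>0$ depend only on $M$.

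(a) Let $X$ be zero in $\G$. In Proposition \ref{split} we then have
$X''\cong X'[1]$, which forces both to be zero in $\G$. Repeating this, we
write $[\CC(X)]$ as a sum of classes of objects with phases in short intervals
which are zero in $\G$. These vanish in $\cC$, so $[\CC(X)]=0$. Every morphism
of $\G$ comes from $\cC$ after multiplying by a power of $T$, and $\CC$ is
additive in $\cC$. This proves (a).

(b) Let $\mathcal P(\phi)$ consist of the objects which, for each $\de>0$, have
a model with phases in $[\phi-\de,\phi+\de]$. It is closed under extensions,
and $\mathcal P(\phi+\pi)=\mathcal P(\phi)[1]$. There are no maps from
$\mathcal P(\phi)$ to $\mathcal P(\phi')$ if $\phi>\phi'$. By \eqref{supp},
its nonzero objects have $Z\in\R_{>0}e^{i\phi}$ and satisfy the support
inequality. It remains to construct Harder--Narasimhan filtrations.

By Proposition \ref{split} we may assume that $X$ has phases in an interval of
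length $\pi/4$. Bisect this interval repeatedly, applying Proposition
\ref{split} to every nonzero factor at each stage. By \eqref{supp} and the
additivity of $Z$, the number of nonzero factors is at most $C|Z(X)|$. This
number never decreases, so it is eventually constant. From then on, each factor
is isomorphic to its only nonzero successor. So it has models with phases in
nested intervals shrinking to a point $\phi_j$, and it lies in
$\mathcal P(\phi_j)$. The $\phi_j$ are nonincreasing. Merging factors of equal
phase gives the filtration.

(d) The first factor of $L$ maps nontrivially to $L$, and $L$ maps
nontrivially to the last factor. Now use $\th^\pm(L)=\th_L$.

(c) Let $X\in\mathcal P(\phi)$ be nonzero, with phases in
$[\phi-\frac1{10},\phi+\frac1{10}]$. Apply Proposition \ref{split} at $\phi$.
The Harder--Narasimhan factors of $X'$ have phases at least $\phi$, and those
of $X''$ have phases at most $\phi$. The triangles $X''[-1]\ra X'\ra X$ and
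$X\ra X''\ra X'[1]$ give the opposite bounds. So $X',X''\in\mathcal P(\phi)$,
and $\Im(e^{-i\phi}\Om)$ has integral zero over both $\CC(X')$ and $\CC(X'')$.
By Proposition \ref{cycle}, this form is nonnegative on the tangent planes of
the first cycle, and nonpositive on those of the second. So both cycles are
special Lagrangian of phase $\phi$.

Multiply the connecting map $X''\ra X'[1]$ by a power of $T$ so that it is
defined in $\cC$, and take its fibre there. This is a model of $X$ with cycle
$\CC(X')+\CC(X'')$. Its phases lie in $[\phi-\frac1{10},\phi+\frac1{10}]$, so
its support is that of its cycle, by Proposition \ref{cycle}.
\end{proof}

\begin{proof}[Proof of Corollaries {\rm\ref{cor1}} and {\rm\ref{cor2}}]
Take $\mathbb L=\{L\}$. The unit of $HF^0(L,L;\La)$ is nonzero, since the
minimal model vanishes in degree $-1$. So $L\ne0$ in $\G$, and Corollary
\ref{cor1} follows by applying Theorem \ref{main}(c),(d) to its factors.

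If $\max\th_L-\min\th_L\le\pi/4$, each factor has $|Z|\le2|Z(\gamma)|$. By
\eqref{supp}, their classes lie in a finite set depending only on $\gamma$.
Choose $\ep\le\pi/4$ smaller than all nonzero angles between $Z(\gamma)$ and
the central charges of these classes. The phases of all factors, and
$\arg Z(\gamma)$, lie in the range of $\th_L$. If this range has length less
than $\ep$, they all coincide, and $L$ is semistable.
\end{proof}

\subsection{Some questions}

The parts of the conjecture in \cite{AJ,Jo} which remain open can now be asked
about the category $\G$.

\begin{quest}
Is the special Lagrangian cycle of a stable object unique? For smooth branes
this is the uniqueness theorem of Thomas and Yau \cite[Th.~4.3]{TY}. In
general it would seem to need a strong maximum principle, refining Lemma
\ref{global}(b) to the case $a=b$.
\end{quest}

\begin{quest}
Is every object of $\G$ a summand of an unobstructed immersed Lagrangian in the
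sense of \cite{AJ}?
\end{quest}

\begin{quest}
Which singularities occur in Theorem \ref{main}(c) for generic $\om$? Can the
cycles be reached by Lagrangian mean curvature flow with surgeries, as proposed
in \cite{Jo}?
\end{quest}

\end{document}
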